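# The surface law for charge fluctuations in three-dimensional Coulomb systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The charge in a large region of an equilibrium Coulomb system is predicted to have variance proportional to the surface area of the region. We prove this for balls in dimension three, with periodic boundary conditions and no assumption on correlations. The result covers the classical one-component plasma, the quantum electron gas, and quantum matter made of electrons and nuclei. It holds at every density and temperature, including quantum ground states. We also prove the surface upper bound, averaged over the centre of the ball, for the confined classical Coulomb gas. The main step is a bound on the second moment of the electric potential that is uniform in the volume.

## 1. Introduction

### 1.1 Previous results

Martin and Yalcin [MY] and Lebowitz [Leb] derived the surface law under the assumption that correlations decay fast enough; see also [JLM]. Such decay is known for certain weakly coupled classical systems [BF, Im]. Correlation inequalities are also available for regularised charge-symmetric systems [FP].

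At general temperature the strongest results concern the classical one-component plasma.

- Chatterjee [Ch] proved the three-dimensional law, up to logarithms, for a hierarchical model.
- In dimension two, Leblé [Le] proved that the number variance in a disc of radius $R$ is $o(R^2)$. Lachièze-Rey [LR] obtained $O(R)$ after averaging over the centre.
- In dimension three, Serfaty [Se] bounded smooth linear statistics. Cohen and Hernández [CH] gave a short proof at the macroscopic scale, on the torus and in $\mathbb R^3$, through an $L^1$ bound on the potential. They record the surface law as a conjecture.
- The best three-dimensional bound for balls is $O(R^2\log R)$, due to Lachièze-Rey [LR]. It holds for the confined gas, averaged over centres in a cube of side $N^{1/3-\delta}$, when $R\le N^b$ and $5b+\delta<1/3$. It also holds for stationary limit points.

For the interacting electron gas and for matter, I know of no earlier unconditional bound below volume order. See [BM] for a review of quantum screening. The logarithm is physically significant, since $R^2\log R$ is the number variance of the *free* Fermi gas at zero temperature [GK].

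### 1.2 Results

Let $\Lambda=(\mathbb R/L\mathbb Z)^3$. Sums over $k$ run over $(2\pi/L)\mathbb Z^3$. The periodic Coulomb kernel is
$$G(x)=\frac{4\pi}{|\Lambda|}\sum_{k\ne0}\frac{e^{ik\cdot x}}{|k|^2},\qquad -\Delta G=4\pi\big(\delta_0-|\Lambda|^{-1}\big).$$
Any net charge is thus neutralised by a uniform background. By scaling, $|G(x)|\le C|x|^{-1}$ and $|\nabla G(x)|\le C|x|^{-2}$, where $|x|$ is the torus distance.

There are finitely many species $\alpha$, with charges $e_\alpha\neq0$, masses $m_\alpha$, finitely many spin states, and particle numbers $\mathbf N=(N_\alpha)$. Put $N=\sum N_\alpha$ and
$$U=\sum_{i<j}e_ie_jG(x_i-x_j),\qquad K=\sum_j\frac{-\Delta_j}{2m_j},\qquad H=K+U .$$
We treat three models.

- **(C) Classical plasma.** There is one species, of charge $1$. The positions have density proportional to $e^{-U/T}$, with $T>0$. Here we set $K=0$.
- **(J) Quantum jellium.** There is one species, of charge $1$, either fermions or bosons.
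- **(M) Quantum matter.** There is one fermionic species of charge $-1$ (electrons) and at least one positive species (nuclei), of either statistics.

In (J) and (M) the state is $e^{-H/T}/\operatorname{Tr}e^{-H/T}$ if $T>0$. If $T=0$, it is any translation-invariant density matrix supported in the ground space, for instance any ground state averaged over translations.

We write $\mathbb P,\mathbb E$ for the law of the positions, which is translation invariant. We assume
$$0<\rho_-\le N_\alpha/|\Lambda|\le\rho_+\quad\text{for all }\alpha,\qquad T\le T_0,\qquad L\ge L_0 .$$
The numbers $\rho_\pm$ and $T_0>0$ are arbitrary. The constants $L_0,c,C>0$ depend only on them and on the species.

Let $B_R=B(0,R)$, and define the charge measure, its potential and its structure factor by
$$\nu=\sum_je_j\delta_{x_j},\qquad V=G*\nu,\qquad S(k)=|\Lambda|^{-1}\,\mathbb E|\hat\nu(k)|^2 .$$

**Theorem 1.** *In each of the models* (C), (J), (M),
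$$\mathbb E\,V(0)^2=\frac{16\pi^2}{|\Lambda|}\sum_{k\neq0}\frac{S(k)}{|k|^4}\le C .$$

**Theorem 2 (surface law).** *In each of the three models, for all $1\le R<L/2$,*
$$\operatorname{Var}\nu(B_R)\le CR^2\qquad\text{and}\qquad\frac1R\int_0^R\operatorname{Var}\nu(B_r)\,dr\ge cR^2 .$$

By Fatou's lemma, the upper bound passes to every infinite-volume limit of the point process. No phase of the system is excluded. In particular, the Coulomb interaction removes the logarithm of the free Fermi gas at every density.

Next consider the confined gas. Let $\mathcal V\in C^2(\mathbb R^3)$ tend to $+\infty$ at infinity, with $\int e^{-\mathcal V/T_0}<\infty$. Assume that the probability measure minimising $\frac12\iint|x-y|^{-1}d\varrho\, d\varrho+\int\mathcal V\,d\varrho$ has a bounded density $\varrho_1$. Let $\Omega$ be an open ball on which $\varrho_1$ has a positive lower bound. Set $\varrho_N(x)=\varrho_1(N^{-1/3}x)$ and $\Omega_N=N^{1/3}\Omega$. Let $x_1,\dots,x_N\in\mathbb R^3$ have density proportional to
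$$\exp\Big(-\frac1T\Big[\sum_{i<j}\frac1{|x_i-x_j|}+N^{2/3}\sum_j\mathcal V(N^{-1/3}x_j)\Big]\Big),$$
and let $\nu=\sum_j\delta_{x_j}$.

**Theorem 3.** *There is $C=C(\mathcal V,\Omega,T_0)$ such that for all $N\geq 1$, $0<T\le T_0$ and $R>0$,*
$$\frac1N\int_{\{x:\ \overline{B(x,R)}\subset\Omega_N\}}\mathbb E\Big[(\nu-\varrho_N)(B(x,R))^2\Big]dx\le CR^2 .$$

Compared with [LR], this removes the logarithm and covers all scales, although the average is over a macroscopic set of centres. I do not prove a bound for a fixed centre in the confined gas, or a central limit theorem.

### 1.3 Method

Chafaï, Hardy and Maïda [CHM] control linear statistics of a Coulomb gas in three steps. They use Poisson's equation to pass from the charge to its field. They smear the charges using superharmonicity. Finally, they compare partition functions by convexity.

Our argument has some similar ingredients, with one more integration by parts. Since
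$$\widehat{1_{B_R}}(k)=4\pi|k|^{-3}(\sin s-s\cos s),\qquad s=R|k|,\tag{1}$$
Plancherel's theorem gives, on $\Lambda$ or on $\mathbb R^3$,
$$\big\|(4\pi)^{-1}(-\Delta u)*1_{B_R}\big\|_2\le2R\,\|u\|_2 .\tag{2}$$
This resembles the Coulomb transport inequality of [CHM]. It requires control of the potential in $L^2$, which the energy alone does not give.

We obtain that control by adding or removing one particle at a place where the potential is extreme. Related classical arguments appear in [CH] and [Th]. Our quantum version uses the energy–entropy balance [BR] and a removal argument of the kind used for ionisation bounds [Li]. The Pauli principle is handled by inserting particles only into empty balls.

**Notation.** Let $\chi_r$ be the uniform probability density on $B_r$, and write $u_r=u*\chi_r$. Put
$$g(x)=\frac1{|x|},\qquad Y(x)=\frac{e^{-|x|}}{|x|},\qquad \tau(s)=\min\big(1,(s-1)_+\big).$$
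For a function of the configuration, $\nabla$ is the gradient in all particle coordinates.

## 2. Energy estimates

We use two standard facts about model (M).

First, let $Q$ be a cube of fixed size, $n_Q$ the number of electrons in it, and $K_Q[\psi]=\sum_{i\text{ electron}}\int1_Q(x_i)|\nabla_i\psi|^2$. Summing the lowest Neumann eigenvalues of $Q$ gives the form inequality [DL]
$$n_Q^{5/3}\le C(n_Q+K_Q).\tag{3}$$

Second, matter with Yukawa interaction is stable [CLY]. For every $a>0$ there is $C_a$ such that on $\mathbb R^3$, for all particle numbers,
$$a\sum_{i\text{ electron}}(-\Delta_i)+\sum_{i<j}e_ie_jY(x_i-x_j)\ge-C_aN .\tag{4}$$
A short proof is included in the appendix.

**Lemma 4.** *Let $\displaystyle\mathcal E=\frac1{|\Lambda|}\sum_{k\ne0}\frac{|\hat\nu(k)|^2}{|k|^2(1+|k|^2)}$. Then $\langle K\rangle+\mathbb E\mathcal E\le C|\Lambda|$ and $\mathbb EU\ge-C|\Lambda|$.*

*Proof.* **Splitting the kernel.** Take a smooth, radial, compactly supported bump with values in $[0,1]$, and let $\xi$ be its dilate by a factor $\ell$. Put $h=\xi^2*\xi^2/\int\xi^4$ and $w=hY$.

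The function $\eta(r)=(1-h(r))e^{-r}$ vanishes at $0$. The Fourier transform of $Y-w$ is $4\pi|k|^{-1}\int_0^\infty\eta(r)\sin(|k|r)\,dr$. Estimating it directly, or after three integrations by parts, bounds it by
$$4\pi\min\Big(\int_0^\infty r|\eta|\,dr,\ \frac{|\eta''(0)|+\|\eta'''\|_1}{|k|^4}\Big).$$
All the quantities involving $\eta$ tend to $0$ as $\ell\to\infty$. Since $\widehat{g-Y}=4\pi/(|k|^2(1+|k|^2))$, we can fix $\ell$ so that
$$\frac{2\pi}{|k|^2(1+|k|^2)}\le\frac{4\pi}{|k|^2}-\hat w(k)\le\frac{6\pi}{|k|^2(1+|k|^2)} .$$
For $L\ge L_0$ we regard $w$ as a function on $\Lambda$. With $U_w=\sum_{i<j}e_ie_jw(x_i-x_j)$,
$$U-U_w=\frac1{2|\Lambda|}\sum_k(\hat G-\hat w)(k)\Big(|\hat\nu(k)|^2-\sum_je_j^2\Big)\ge\pi\mathcal E-C|\Lambda| .$$

**The short-range part.** In (C) and (J) we have $U_w\ge0$. In (M) we use the sliding method of [CLY]. Fix $z\in\Lambda$ and put $\xi_j=\xi(x_j-z)$. For a set $I$ of particles, apply (4) in the variables $(x_j)_{j\in I}$ to $\psi\prod_{j\in I}\xi_j\prod_{j\notin I}(1-\xi_j^2)^{1/2}$. Summing over $I$ gives
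$$a\sum_i\|\nabla_i(\xi_i\psi)\|^2+\Big\langle\psi,\Big[\sum_{i<j}e_ie_j\xi_i^2\xi_j^2Y(x_i-x_j)+C_a\sum_j\xi_j^2\Big]\psi\Big\rangle\ge0 .$$
Integrating in $z$ and taking $a$ small gives $U_w\ge-K/2-CN$. In all three models, therefore,
$$H\ge\tfrac12K+\pi\mathcal E-C|\Lambda| .\tag{5}$$
It now suffices to show $\langle H\rangle\le C|\Lambda|$.

**The mean energy.** In (C), $\mathbb EU$ is a nonincreasing function of $1/T$ that vanishes at $1/T=0$. Hence $\mathbb EU\le0$.

In the quantum case, take a trial state made of Slater determinants of the lowest plane waves for fermions and constants for bosons. Its direct energy vanishes and its exchange energy is nonpositive. So the ground state energy satisfies $E_0\le C|\Lambda|$.

Let $\mathcal S\ge0$ be the entropy of our state. Then $\langle H\rangle-T_0\mathcal S\le\langle H\rangle-T\mathcal S\le E_0$. By the Gibbs variational principle and (5),
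$$\langle H\rangle-2T_0\mathcal S\ge-2T_0\log\operatorname{Tr}e^{-K/(4T_0)}-C|\Lambda|\ge-C|\Lambda| .$$
The last step uses $\operatorname{Tr}e^{-K/(4T_0)}\le e^N\prod_\epsilon(1-e^{-1-\epsilon/(4T_0)})^{-1}\le e^{C|\Lambda|}$, where $\epsilon$ runs over the one-particle levels. Eliminating $\mathcal S$ gives $\langle H\rangle\le C|\Lambda|$. ∎

Define the local quantities
$$W=V_1(0),\qquad O=\int_{B_2}|V-W|,\qquad\Gamma=|\nabla W|^2,\qquad n=\#\{j:x_j\in B_3\}.$$
For fixed $\mathbf N$ and $L$, the function $W$ is bounded and Lipschitz. Also $\mathbb EW=0$, because $\int_\Lambda V=0$.

**Lemma 5.** *In all three models,*
$$\mathbb E(V(0)-W)^2+\mathbb EO^2+\mathbb En^{5/3}+\mathbb E\Gamma\le C.$$
*In* (C) *and* (J), *also $\mathbb En^2+\mathbb E\Gamma^2\le C$.*

*Proof.* For $\varphi\in L^2(\Lambda)$, translation invariance gives
$$\operatorname{Var}\int\varphi\,d\nu=\frac1{|\Lambda|}\sum_{k\ne0}|\hat\varphi(k)|^2S(k).\tag{6}$$
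By Lemma 4, this is bounded whenever $|\hat\varphi(k)|^2\le C/(|k|^2(1+|k|^2))$. The choice $\varphi=G(y-\cdot)-G*\chi_1$ with $y\in B_2$ gives the first two bounds.

Next take $\varphi$ smooth with $1_{B_3}\le\varphi\le1_{B_4}$. Then $\mathbb E(\int\varphi\,d\nu)^2\le C$, which gives $\mathbb En^2\le C$ in (C) and (J). In (M) we have $n\le C(|\int\varphi\,d\nu|+n_Q)$ with $Q=[-4,4]^3$. Translation invariance gives $\langle K_Q\rangle\le C\langle K\rangle/|\Lambda|\le C$. So (3) yields $\mathbb En^{5/3}\le C$.

Finally, let $n(y)$ be the number of particles in $B(y,3)$. Then
$$\Gamma\le C\sum_j(1+|x_j|)^{-4}\le C\int_\Lambda(1+|y|)^{-4}n(y)\,dy .$$
Minkowski's inequality gives the bounds on $\Gamma$. ∎

## 3. Adding and removing a particle

Let $Z(\mathbf N)$ be $\operatorname{Tr}e^{-H/T}$ in the quantum case and $\frac1{N!}\int e^{-U/T}$ in (C). Let $F=-T\log Z$, with $F=E_0$ at $T=0$. Define
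$$\mu_\alpha^+=F(\mathbf N+1_\alpha)-F(\mathbf N),\qquad\mu_\alpha^-=F(\mathbf N)-F(\mathbf N-1_\alpha),$$
$$V^{(j)}=\sum_{i\ne j}e_iG(x_j-x_i).$$

**Lemma 6.** *Let $\lambda>0$, and let $\Theta:\Lambda^N\to[0,1]$ be Lipschitz and symmetric within each species.*

*(a) Let $z\in\Lambda$ and $r\le1$. Let $f=r^{-3/2}f_1((\cdot-z)/r)$, where $f_1\in C_c^\infty(B_1)$ is a fixed real function with $\|f_1\|_2=1$. If $\Theta$ vanishes whenever $B(z,r)$ contains a particle, then*
$$\mathbb E\Big[\Theta^2\Big(\mu_\alpha^+-e_\alpha\!\int f^2V\Big)\Big]\le(\lambda+Cr^{-2})\,\mathbb E\Theta^2+C\,\mathbb E|\nabla\Theta|^2+Ce^{-\lambda/T_0}.\tag{7}$$

*(b) Let $f:\Lambda\to[0,1]$ be Lipschitz, and put $\Phi_j=f(x_j)\Theta$. Then, with sums over the particles of species $\alpha$,*
$$\mathbb E\sum_{j}\Phi_j^2\big(e_\alpha V^{(j)}-\mu_\alpha^--\lambda\big)\le C\,\mathbb E\sum_{j}|\nabla\Phi_j|^2+C\|f\|_2^2\,e^{-\lambda/T_0}.\tag{8}$$

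*Proof.* For real $s$ and $0<T\le T_0$, the inequality $y\ge-Te^{-y/T}$ with $y=s+\lambda$ gives
$$s\ge-\lambda-T_0e^{-\lambda/T_0}e^{-s/T}.\tag{9}$$

**Classical case.** The definition of $Z$ and translation invariance give
$$\mathbb E\,e^{-(V(x)-\mu^+)/T}=\frac{N+1}{|\Lambda|},\qquad\mathbb E\sum_jf(x_j)^2e^{(V^{(j)}-\mu^-)/T}=\|f\|_2^2 .$$
For (a), take $s=V(x)-\mu^+$ in (9), multiply by $\Theta^2f(x)^2$, integrate in $x$ and take expectations. For (b), take $s=\mu^--V^{(j)}$, multiply by $\Phi_j^2$, sum over $j$ and take expectations.

**Quantum case.** Write the state as $\sum_lp_l|\psi_l\rangle\langle\psi_l|$ with $H\psi_l=E_l\psi_l$. Let $H'$ be a semibounded operator on another Hilbert space, with quadratic form $H'[\cdot]$. Let $A$ be a bounded operator into that space which is also bounded between the form domains. Suppose that
$$\operatorname{Tr}\big(A^*e^{-H'/T}A\big)\le\kappa\, e^{-\mu/T}Z(\mathbf N).$$
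Apply (9) to the operator $s=H'-E_l-\mu$ and the vector $A\psi_l$. Summing with the weights $p_l=e^{-E_l/T}/Z(\mathbf N)$ gives
$$\sum_lp_l\Big(H'[A\psi_l]-(E_l+\mu-\lambda)\|A\psi_l\|^2\Big)\ge-\kappa T_0e^{-\lambda/T_0}.\tag{10}$$
At $T=0$, (10) is immediate whenever $H'\ge E_0+\mu$. This condition holds in both applications below.

We also use the standard identity, valid for real Lipschitz $\Phi$ with or without symmetry,
$$H[\Phi\psi_l]-E_l\|\Phi\psi_l\|^2=\sum_j\frac1{2m_j}\|(\nabla_j\Phi)\psi_l\|^2 .\tag{11}$$

*Part (a).* Let $H'$ be the Hamiltonian for $\mathbf N+1_\alpha$. Let $A\psi=a_\alpha^\dagger(f)\Theta\psi$, where $a^\dagger_\alpha(f)$ creates a particle with wave function $f$ and a fixed spin.

The vector $A\psi$ is $(N_\alpha+1)^{-1/2}$ times a signed sum of $N_\alpha+1$ permuted copies of $f\otimes\Theta\psi$. In each copy a different particle is the only one in $B(z,r)$. The copies, and their gradients, therefore have disjoint supports up to null sets. Consequently $\|A\psi\|=\|\Theta\psi\|$ and
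$$H'[A\psi]=H[\Theta\psi]+\Big\langle\Theta\psi,\Big(\frac{\|\nabla f\|_2^2}{2m_\alpha}+e_\alpha\int f^2V\Big)\Theta\psi\Big\rangle .$$
Since $\|A\|\le1$, we may take $\kappa=1$ and $\mu=\mu_\alpha^+$. Now (10) and (11) give (7).

*Part (b).* Let particle $1$ belong to species $\alpha$. Embed the Hilbert space for $\mathbf N$ into $\mathfrak h\otimes\mathcal H_{\mathbf N-1_\alpha}$, where $\mathfrak h$ is the one-particle space. On this larger space put
$$H'=\frac{-\Delta_1}{2m_\alpha}+H_{\mathbf N-1_\alpha}=H-e_\alpha V^{(1)},\qquad A\psi=\sqrt{N_\alpha}\,\Phi_1\psi .$$
Let $(v_q)$ be the plane-wave basis of $\mathfrak h$, with kinetic energies $\epsilon_q\ge0$. For a unit vector $\phi\in\mathcal H_{\mathbf N-1_\alpha}$ we have $A^*(v_q\otimes\phi)=\Theta\, a_\alpha^\dagger(fv_q)\phi$. For either statistics, the canonical relations give
$$\|A^*(v_q\otimes\phi)\|^2\le\frac{\|f\|_2^2}{|\Lambda|}+\|a_\alpha(fv_q)\phi\|^2 .$$
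Moreover,
$$\sum_qe^{-\epsilon_q/T}\le C|\Lambda|,\qquad\sum_q\|a_\alpha(fv_q)\phi\|^2=\Big\langle\phi,\sum_{j\in\alpha}f(x_j)^2\phi\Big\rangle .$$
Sum over an eigenbasis of $H_{\mathbf N-1_\alpha}$ with Boltzmann weights. Its Gibbs state has constant density, so
$$\operatorname{Tr}(A^*e^{-H'/T}A)\le C\|f\|_2^2\,Z(\mathbf N-1_\alpha).$$
Thus (10) holds with $\kappa=C\|f\|_2^2$ and $\mu=-\mu_\alpha^-$. Together with (11) and symmetry, this is (8). ∎

## 4. Deep potential wells are rare

**Proposition 7.** *For every species $\alpha$, the variable $D=(\mu_\alpha^+-e_\alpha W)_+$ satisfies $\mathbb ED^2\le C$.*

*Proof.* Let $\varepsilon\in(0,1)$, to be chosen below, and let $t\ge1/\varepsilon$. For $z\in B_1$ apply (7) with
$$r=(\varepsilon t)^{-1/2},\qquad\lambda=\varepsilon t,\qquad\Theta=\theta_z\,\tau(D/t),\qquad\theta_z=\tau\Big(\frac{\min_j|x_j-z|}{r}\Big).$$
The minimum is a $1$-Lipschitz function of the configuration. Hence
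$$\Theta^2\le1_{D>t},\qquad|\nabla\Theta|^2\le2\varepsilon t\,1_{D>t}+Ct^{-2}\Gamma .$$
On $\{D>t\}$ we have
$$\mu_\alpha^+-e_\alpha\int f^2V\ge D-|e_\alpha|\int f^2|V-W| .$$

Now average over $z\in B_1$. The average of $\int f^2|V-W|$ is at most $O$. Also $\theta_z=1$ unless $z$ is within $2r$ of a particle. So the average of $\theta_z^2$ is at least $1-8r^3n$, which is at least $1/2$ when
$$t\ge M:=\varepsilon^{-1}(16n)^{2/3}.$$
On $\{D\ge2t,\ M\le t\}$, the average of $\Theta^2D$ is therefore at least $t$. Using $\mathbb E\Gamma\le C$, we obtain
$$t\,\mathbb P(D\ge2t)\le t\,\mathbb P(M>t)+C\varepsilon t\,\mathbb P(D>t)+C\,\mathbb E[O\,1_{D>t}]+Ct^{-2}+Ce^{-\varepsilon t/T_0},$$
with $C$ independent of $\varepsilon$. Integrating over $t\ge1/\varepsilon$ gives
$$\tfrac18\mathbb ED^2\le C\varepsilon\,\mathbb ED^2+C\,\mathbb E[OD]+C_\varepsilon\big(1+\mathbb En^{4/3}\big).$$
We know $\mathbb ED^2<\infty$, since $W$ is bounded. Fix $\varepsilon$ small, and conclude with Cauchy–Schwarz and Lemma 5. ∎

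**Lemma 8.** *For every $\alpha$, we have $|\mu_\alpha^+|\le C$ and $\mu_\alpha^-\le C$.*

*Proof.* Since $\mathbb EW=0$, Proposition 7 gives $\mu_\alpha^+\le\mathbb ED\le C$.

Everything proved so far also applies when each particle number is changed by at most one, with density bounds $\rho_-/2$ and $2\rho_+$. At $T=0$ we use the normalised ground-space projections for those systems. As $\mu_\gamma^-(\mathbf N')=\mu_\gamma^+(\mathbf N'-1_\gamma)$, we get $\mu_\gamma^-(\mathbf N')\le C$ for all $\gamma$, both for $\mathbf N'=\mathbf N$ and for $\mathbf N'=\mathbf N+1_\alpha$.

For $\mathbf N'=\mathbf N+1_\alpha$, apply (8) with $f=\Theta=\lambda=1$ and sum over species. Since $\sum_je_jV^{(j)}=2U$, Lemma 4 gives
$$\sum_\gamma N'_\gamma\,\mu_\gamma^-(\mathbf N')\ge2\,\mathbb E_{\mathbf N'}U-C|\Lambda|\ge-C|\Lambda| .$$
Each term on the left is at most $C|\Lambda|$, so each is also at least $-C|\Lambda|$. Hence $\mu_\alpha^+(\mathbf N)=\mu_\alpha^-(\mathbf N')\ge-C$. ∎

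Proposition 7 and Lemma 8 give
$$\mathbb E\,(e_\alpha W)_-^2\le C\qquad\text{for every }\alpha.\tag{12}$$

**Proof of Theorem 1 for (M).** Both signs of charge occur, so (12) gives $\mathbb EW^2\le C$. Lemma 5 then gives $\mathbb EV(0)^2\le C$. The identity in the theorem is (6) with $\varphi=G$. ∎

## 5. One-component systems

In (C) and (J), inequality (12) and Lemma 5 give $\mathbb EV(0)_-^2\le C$. To bound the positive part we remove particles. The following deterministic lemma will also be used in Section 7.

**Lemma 9.** *Work on $\Lambda$ with kernel $G$, or on $\mathbb R^3$ with kernel $g$. Let $\nu=\sum_{j=1}^N\delta_{x_j}$ with distinct points. Let $\varrho\ge0$ be a bounded, compactly supported density of mass $N$. Let $u$ be the potential of $\nu-\varrho$ plus any constant. Let $u^{(j)}$ be the value at $x_j$ of $u$ with the contribution of $\delta_{x_j}$ omitted, and put $b_j=(u_-*\chi_3)(x_j)$. Then, with $C$ depending only on $\|\varrho\|_\infty$:*

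*(a) For $r\in\{1,3\}$ and $\varphi$ nondecreasing and locally Lipschitz,*
$$\int\varphi(u_r)\,(\varrho*\chi_r)\le\int\varphi(u_r)\,(\nu*\chi_r).$$

*(b) If $|y-x_j|\le2$, then $u^{(j)}\ge u_1(y)/27-b_j-C$.*

*(c) $\sum_jb_j^2\le CN+2\int u_-^2\,(\varrho*\chi_3*\chi_3)$.*

*Proof.* (a) By Poisson's equation, the right side minus the left side equals $\frac1{4\pi}\int\varphi'(u_r)|\nabla u_r|^2\ge0$. On $\mathbb R^3$ there is no boundary term, because $u_r$ is bounded and neutrality gives $\nabla u_r=O(|x|^{-3})$.

(b) We have $\Delta u\le C$, and this remains true when one particle is omitted. The mean value inequality therefore gives
$$u\ge u_3-C,\qquad u^{(j)}\ge u_3(x_j)-C .$$
The second bound also uses that the omitted term has bounded average over $B(x_j,3)$. Since $B(y,1)\subset B(x_j,3)$,
$$u_3(x_j)=(u_+*\chi_3)(x_j)-b_j\ge u_1(y)/27-b_j .$$

(c) Use Jensen's inequality, then $u\ge u_3-C$, then (a) with $\varphi(s)=-s_-^2$:
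$$\sum_jb_j^2\le\int u_-^2\,(\nu*\chi_3)\le CN+2\int(u_3)_-^2\,(\nu*\chi_3)\le CN+2\int(u_3)_-^2\,(\varrho*\chi_3).$$
Finally, $(u_3)_-^2\le u_-^2*\chi_3$. ∎

**Proof of Theorem 1 for (C) and (J).** Apply Lemma 9 with $u=V$ and $\varrho=N/|\Lambda|$. Let $f(x)=(1-|x|^2/4)_+^2$, so that $f^2\le f$ and $|\nabla f|^2\le4f$. Put
$$m=\sum_jf(x_j)^2\le n,\qquad b^2=\sum_{x_j\in B_2}(1+b_j)^2 .$$
By translation invariance and Lemma 9(c),
$$\mathbb Eb^2=\frac{|B_2|}{|\Lambda|}\,\mathbb E\sum_j(1+b_j)^2\le C\big(1+\mathbb EV(0)_-^2\big)\le C .$$

For $t\ge1$, apply (8) with $\Theta=\tau(W/t)$ and $\lambda=t/54$. Where $\Phi_j\ne0$ we have $x_j\in B_2$ and $W>t$. There, Lemmas 8 and 9(b) give
$$V^{(j)}-\mu^--\lambda\ge W/54-b_j-C .$$
Also $|\nabla\Phi_j|^2\le8f(x_j)1_{W>t}+2t^{-2}f(x_j)^2\Gamma$. Therefore
$$\mathbb E\big[mW\tau(W/t)^2\big]\le C\,\mathbb E\Big[1_{W>t}\sum_jf(x_j)(1+b_j)\Big]+Ct^{-2}\,\mathbb E[m\Gamma]+Ce^{-t/(54T_0)} .$$
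The sum over $j$ is at most $m^{1/2}b$, and $\mathbb E[m\Gamma]\le C$ by Lemma 5. Integrate over $t\ge1$, using
$$\int_1^\infty W\tau(W/t)^2dt\ge W_+(W/2-1)_+\ge\tfrac14W_+^2-1 .$$
This yields
$$\mathbb E[mW_+^2]\le C+C\big(\mathbb E[mW_+^2]\big)^{1/2}(\mathbb Eb^2)^{1/2},$$
so $\mathbb E[mW_+^2]\le C$.

Now take expectations in Lemma 9(a) with $\varphi(s)=s_+^2$ and $r=1$. By translation invariance,
$$\frac N{|\Lambda|}\,\mathbb EW_+^2\le\mathbb E\big[W_+^2\,(\nu*\chi_1)(0)\big]\le C\,\mathbb E[mW_+^2]\le C .$$
With (12) and Lemma 5, this proves the theorem. ∎

## 6. Proof of Theorem 2

**Upper bound.** By (6) and Theorem 1,
$$\operatorname{Var}\int\varphi\,d\nu\le C\sup_{k\ne0}|k|^4|\hat\varphi(k)|^2 .$$
For $\varphi=1_{B_R}$, formula (1) bounds the right side by $CR^2$.

The same argument applies to dilates of any smooth convex body with positive curvature, whose indicator has the same Fourier decay. Some restriction on shape is to be expected in a statement that allows crystals, since a randomly shifted cubic lattice can have variance of order $R^4$ in aligned cubes.

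**Lower bound.** We average over the radius, as in Beck [Be]. By (1), for $R\ge1\ge r_0$,
$$\frac1R\int_0^R|\widehat{1_{B_r}}(k)|^2dr\ge c\min(R^6,R^2|k|^{-4})\ge cR^2\,|\widehat{1_{B_{r_0}}}(k)|^2 .$$
By (6), it suffices to find a constant $r_0\in(0,1]$ with $\operatorname{Var}\nu(B_{r_0})\ge c$.

Take $r_0$ small enough that the mean number $\bar n$ of particles in $B_{r_0}$ is at most $1/2$. In (C) and (J), the variable $\nu(B_{r_0})$ is a nonnegative integer, so its variance is at least $\bar n-\bar n^2\ge c$.

In (M), the ball $B_{r_0}$ is empty with probability at least $1/2$. It is enough to show that it contains exactly one particle with probability at least $c$.

By Hölder's inequality and $\mathbb En^{5/3}\le C$, the ball $B_1$ is nonempty with probability at least some constant $c_0>0$. Choose $n_0$ with $\mathbb P(n>n_0)\le c_0/4$. Freeze all particles except the $i$-th, and suppose at most $n_0$ of them lie in $B_3$. The set $A$ of points of $B_1$ within $2r_0$ of a frozen particle has volume at most $Cn_0r_0^3$. The Hölder and Sobolev inequalities give
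$$\int_A|\psi|^2dx_i\le Cn_0^{2/3}r_0^2\int_{B_1}\big(|\nabla_i\psi|^2+|\psi|^2\big)dx_i .$$
Integrate over the frozen variables, sum over $i$, and use Lemma 4 with translation invariance. The probability that $n\le n_0$ and some particle in $B_1$ has a neighbour within $2r_0$ is then at most $Cn_0^{2/3}r_0^2$. For small $r_0$ this is at most $c_0/4$.

So with probability at least $c_0/2$, some particle in $B_1$ has no neighbour within $2r_0$. On that event, $B(z,r_0)$ contains exactly one particle for all $z$ in a subset of $B_2$ of volume $|B_{r_0}|$. By translation invariance, $B_{r_0}$ contains exactly one particle with probability at least $c_0r_0^3/16$. ∎

## 7. Proof of Theorem 3

Write $\varrho=\varrho_N$. By the Euler–Lagrange equations for the equilibrium measure (see [CHM]), the constant in
$$\zeta=g*\varrho+N^{2/3}\mathcal V(N^{-1/3}\,\cdot)-\text{const}$$
can be chosen so that $\zeta\ge0$ everywhere and $\zeta=0$ on $\operatorname{supp}\varrho$. Scaling gives $\int e^{-\zeta/T}\le CN$.

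Within distance $12$ of $\operatorname{supp}\varrho$ we have $|\Delta\zeta|\le C$. Harnack's inequality then gives $\zeta\le C$ on the $6$-neighbourhood $\Sigma$ of $\operatorname{supp}\varrho$.

Let $u$ be $g*(\nu-\varrho)$ minus the random constant that makes $\int u\varrho=0$. We use the notation of Lemma 9, and put
$$I=\int e^{-(u+\zeta)/T}dx,\qquad J=\sum_je^{u^{(j)}/T}.$$

**Step 1: resampling, as in [CH].** Given the other particles, $x_j$ has a density $p_j(x)$ proportional to $\exp(-[u(x)-g(x-x_j)+\zeta(x)]/T)$. The random constant in $u$ cancels on normalising. Since $g\ge0$, the normalising integral is at least $I$. Hence
$$\mathbb E\big[I\,e^{u^{(j)}/T}\big]\le\mathbb E\Big[\frac{e^{-\zeta(x_j)/T}}{p_j(x_j)}\Big]=\int e^{-\zeta/T}\le CN ,$$
and so $\mathbb E[IJ]\le CN^2$.

**Step 2: deterministic lower bounds.** Jensen's inequality gives $I\ge c\int e^{-u/T}\varrho\ge cN$. Let
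$$\mathcal E'=\iint(g-Y)(x-y)\,d(\nu-\varrho)(x)\,d(\nu-\varrho)(y)\ge0 .$$
Since $Y\ge0$, $Y*\varrho\le C$ and $(g-Y)(0)=1$,
$$\sum_ju^{(j)}=\iint_{x\ne y}g(x-y)\,d(\nu-\varrho)(x)\,d(\nu-\varrho)(y)\ge\mathcal E'-CN .\tag{13}$$
Jensen's inequality now gives $J\ge Ne^{-C/T}$.

**Step 3: the potential.** Steps 1 and 2 give $\mathbb EJ\le CN$ and $\mathbb E\int e^{-(u+\zeta+C)/T}\le CN$. Using $s_+^2\le2T_0^2e^{s/T}$ and (13), we obtain
$$\mathbb E\sum_j(u^{(j)})_+^2+\mathbb E\int_\Sigma u_-^2+\mathbb E\mathcal E'\le CN .$$
Parts (a), (b) and (c) of Lemma 9, applied in that order, give
$$\mathbb E\int(u_1)_+^2\,(\varrho*\chi_1)\le\mathbb E\sum_j\big((u_1)_+^2*\chi_1\big)(x_j)\le C\,\mathbb E\sum_j\Big((u^{(j)})_+^2+b_j^2+1\Big)\le CN .$$
By Plancherel's theorem, $\|u-u_1\|_2^2\le C\mathcal E'$. Also $\varrho*\chi_1\ge c$ on $\Omega_N\subset\Sigma$. Therefore
$$\mathbb E\int_{\Omega_N}u^2\le CN.$$

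**Step 4: conclusion.** Apply (2) to $u1_{\Omega_N}$. For almost every $x$ with $\overline{B(x,R)}\subset\Omega_N$, the function on the left of (2) equals $(\nu-\varrho)(B(x,R))$. The theorem follows. ∎

## Appendix: proof of (4)

We use two classical inequalities.

- Baxter's inequality [Ba]: the Coulomb energy of charges $-1$ at points $y_i$ and nuclei of a common charge $z$ is at least $-(2z+1)\sum_i\operatorname{dist}(y_i,\text{nuclei})^{-1}$.
- The Lieb–Thirring inequality [LT]: for fermions and $v\ge0$, we have $\sum_i(-\Delta_i-v(x_i))\ge-C\int v^{5/2}$.

Fix a configuration, with Coulomb energy $U_g$ and Yukawa energy $U_Y$. Put $\sigma=-\frac1{4\pi}Y*\nu\in L^1\cap L^2$, so that $\|\sigma\|_1\le CN$. Since $\hat\sigma=-\hat\nu/(1+|k|^2)$, a Fourier computation gives
$$U_Y=\tilde U+2\pi\|\sigma\|_2^2+\tfrac12\sum_je_j^2,\qquad\tilde U:=U_g+\int(g*\sigma)\,d\nu+\tfrac12\int(g*\sigma)\,\sigma .$$

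Let $z$ be the largest nuclear charge. Then $\tilde U$ is the mean Coulomb energy of the following random configuration, in which all choices are independent:

1. Keep all electrons.
2. Keep nucleus $j$ with probability $e_j/z$, and give it charge $z$.
3. Add a Poisson process $\Pi$ of charges $z$ with intensity $\sigma_+/z$.
4. Add a Poisson process of charges $-1$ with intensity $\sigma_-$.

Let $d(x)$ be the distance to the original nuclei, and let $q(x)$ be the mean of $\operatorname{dist}(x,\Pi)^{-1}$. Baxter's inequality gives
$$\tilde U\ge-C\sum_{i\text{ electron}}(d^{-1}+q)(x_i)-C\int\sigma_-\,(d^{-1}+q).$$

For a finite set $P$ we have $\int(\operatorname{dist}(x,P)^{-1}-1)_+^2dx\le4\pi\,\#P$. So the last integral is at most $CN+C\sqrt N\|\sigma\|_2$.

For $s\le1$ we have $q(x)\le s^{-1}+Cs^{1/2}\|\sigma\|_{L^2(B(x,1))}$. Optimising in $s$ gives $q(x)\le C+C\|\sigma\|^{2/3}_{L^2(B(x,1))}$. Tile $\mathbb R^3$ by unit cubes $Q$. Young's inequality gives
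$$\sum_{i\text{ electron}}q(x_i)\le CN+\varepsilon\|\sigma\|_2^2+C_\varepsilon\sum_Qn_Q^{3/2}.$$
Absorbing the terms in $\|\sigma\|_2$ into $2\pi\|\sigma\|_2^2$, we find
$$U_Y\ge-C\Big(N+\sum_{i\text{ electron}}\big(d(x_i)^{-1}-1\big)_++\sum_Qn_Q^{3/2}\Big).$$
Each of the two sums is bounded by an arbitrarily small multiple of the electron kinetic energy plus $O(N)$. For the first, use the Lieb–Thirring inequality and $\int(d^{-1}-1)_+^{5/2}\le CN$. For the second, use (3) and $n_Q^{3/2}\le\varepsilon n_Q^{5/3}+C_\varepsilon n_Q$. This proves (4). ∎
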